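\documentclass[11pt, reqno]{amsart}
\usepackage{amsfonts, amssymb}
\usepackage{hyperref}
\usepackage{parskip}
\usepackage{fullpage}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\uA}{\underline{\mathcal{A}}}
\newcommand{\uF}{\underline{\mathcal{F}}}
\newcommand{\un}{\underline{\nabla}}
\newcommand{\uD}{\underline{\Delta}}
\newcommand{\su}{\mathfrak{su}(2)}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ls}{\lesssim}

\title[Soliton resolution for Chern-Simons-Schr\"odinger]{Soliton resolution for self-dual Chern-Simons-Schr\"odinger without symmetry}
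\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the asymptotic behavior of large solutions to the self-dual
Chern-Simons-Schr\"odinger equation in the plane, with no symmetry assumption.
Every finite energy solution that blows up in finite time splits into finitely many
Jackiw-Pi solitons and a radiation term, up to an error that vanishes at a polynomial
rate. Every global solution of finite energy and variance splits into traveling
solitons and a free wave. The proof places an auxiliary $SU(2)$ connection in the heat
gauge, where it stays regular up to the blow-up time.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The Chern-Simons-Schr\"odinger system of Jackiw and Pi \cite{JP1,JP2} describes
nonrelativistic particles in the plane, each carrying a magnetic flux. See \cite{GL}
for a derivation of a system of this type from the dynamics of many anyons.
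The unknowns are a complex field $\phi$ and a real one-form $A$ on $\R^{2+1}$. Set
\[
D_\alpha=\partial_\alpha+iA_\alpha,\qquad J_j=\Im(\bar\phi D_j\phi).
\]
The index $0$ refers to time, Roman indices are spatial, and repeated spatial indices are
summed. At the self-dual value of the coupling constant the system reads
\begin{equation}\label{CSS}
\begin{cases}
D_0\phi=iD_jD_j\phi+i|\phi|^2\phi\\
\partial_tA_1-\partial_1A_0=-J_2\\
\partial_tA_2-\partial_2A_0=J_1\\
\partial_1A_2-\partial_2A_1=-\frac12|\phi|^2.
\end{cases}
\end{equation}
We identify $x\in\R^2$ with $z=x_1+ix_2$ and write $\partial_\pm=\partial_1\pm i\partial_2$,
with the same convention for $D_\pm$, $A_\pm$ and other vector quantities.

The system is gauge invariant, Galilean invariant and $L^2$ critical, and it has a
pseudoconformal symmetry. It conserves the \emph{charge} and the \emph{energy},
\[
M(\phi)=\int|\phi|^2dx,\qquad
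E(\phi)=\frac12\int |D_x\phi|^2-\frac12|\phi|^4\,dx=\frac12\int|D_+\phi|^2dx .
\]
The last identity is what is meant by self-duality. States of zero energy are static
solutions, and they are explicit \cite{JP1,HY,ALN}. For a pair $p=(P,Q)^T$ of coprime
polynomials in $z$ let
\begin{equation}\label{soliton}
S[p]=\sqrt8\,\frac{P'Q-PQ'}{|P|^2+|Q|^2},\qquad
\cM_d=\{S[p]:\ \max(\deg P,\deg Q)=d\}.
\end{equation}
The elements of $\cM_d$ are the \emph{Jackiw-Pi solitons} of degree $d$. They have
charge $8\pi d$, and $\cM_0=\{0\}$. Each $\cM_d$ is invariant under translation, phase
rotation and $L^2$ scaling. For $d\ge2$ it also contains configurations of several bubbles
at different positions or scales.

Local wellposedness is known in $H^2$ \cite{BBS}, in $H^1$ \cite{Huh,Lim}, and for small
data in $H^s$, $s>0$ \cite{LST}. Small localized solutions scatter \cite{OP}. Large
solutions have mostly been studied under the equivariant ansatz $\phi=e^{im\theta}u(t,r)$.
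In that class \cite{LS} proves scattering below the charge of the soliton, \cite{LL} treats
the threshold, and \cite{KK,KKO1} construct blow-up solutions.

The result closest to ours is due to Kim, Kwon and Oh \cite{KKO2}. They prove soliton
resolution for equivariant solutions, with data in $H^1$ for finite time blow-up and with
data of finite variance in the global case. Their argument relies on the symmetry: the
soliton sits at the origin, the equation is defocusing outside it, and so at most one
bubble appears. Without symmetry one has to allow bubbles of any degree, at several points
and several scales. To our knowledge soliton resolution for \eqref{CSS} has been open in
that setting. For a related one dimensional model, the Calogero-Moser derivative NLS, it
was proved in \cite{TK}.

The aim of this article is to prove soliton resolution for \eqref{CSS} in the same classes
of data as \cite{KKO2}, with the symmetry assumption removed. Two gauge choices are
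involved, one for the statement and one for the proof. We describe both in the next section
and then give the main results.

\section{Gauge selection}

We state our results in the Coulomb gauge $\partial_jA_j=0$, in which the solitons have the
form \eqref{soliton}. Put
\[
\xi=D_+\phi,\qquad V=A_0-\tfrac12|\phi|^2 .
\]
We have $D_-D_+=D_jD_j+\frac12|\phi|^2$ and
$\bar\phi\xi=\frac12\partial_+|\phi|^2+iJ_+$. Therefore \eqref{CSS} becomes
\begin{equation}\label{CSSC}
\partial_t\phi+iV\phi=iD_-\xi,\qquad
A_+=-\frac{i}{4\pi\bar z}*|\phi|^2,\qquad
V=-\Re\Big(\frac1{2\pi z}*(\bar\phi\xi)\Big).
\end{equation}
By a \emph{solution} on an interval $I$ we mean a function $\phi\in C(I;H^1)$ which
satisfies \eqref{CSSC} in the sense of distributions. By the Hardy-Littlewood-Sobolev
inequality, $A_x,V\in C(I;L^4)$, $\xi\in C(I;L^2)$ and $\partial_t\phi\in C(I;H^{-1})$.

We use the following result of Lim \cite{Lim}. Each $\phi_0\in H^1$ gives rise to a maximal
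solution on an interval $[0,T)$. On compact subintervals it is the limit in $C_tH^1$ of
smooth solutions, and it conserves $M$ and $E$. If $T<\infty$, its $H^1$ norm is unbounded.

At a blow-up time the curvature $-\frac12|\phi|^2$ of $A$ concentrates, so $A$ becomes
singular in every gauge. The quantity that stays bounded is $\|\xi\|_{L^2}$. We therefore
combine $A$ and $\phi$ into a larger connection whose curvature is $\xi$. Let
\[
\sigma=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
N=\begin{pmatrix}0&1\\0&0\end{pmatrix},
\]
and define the $\su$-valued one-form $\cA$ by
\begin{equation}\label{cA}
\cA_0=\frac i2V\sigma,\qquad
\cA_-=\frac i2A_-\sigma+\frac{\phi}{\sqrt2}N,\qquad
\cA_+=\frac i2A_+\sigma-\frac{\bar\phi}{\sqrt2}N^* .
\end{equation}
The fact that zero energy states give flat connections of this kind is classical
\cite{DJPT}. We write $\nabla_\alpha=\partial_\alpha+\cA_\alpha$ on $\C^2$-valued functions
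and $\nabla_\alpha=\partial_\alpha+[\cA_\alpha,\cdot\,]$ on matrices. The curvature is
\[
\cF_{\alpha\beta}=\partial_\alpha\cA_\beta-\partial_\beta\cA_\alpha+[\cA_\alpha,\cA_\beta].
\]
A gauge transformation $g$ with values in $SU(2)$ replaces $\cA$ by
\begin{equation}\label{a}
a_\alpha=g\cA_\alpha g^{-1}-\partial_\alpha g\,g^{-1}.
\end{equation}

To choose $g$ we follow Liu, Smith and Tataru \cite{LST}. Building on Demoulini \cite{De},
they impose the \emph{heat gauge} $A_0=\partial_jA_j$. In that gauge the potential solves a
heat equation whose source is determined by the curvature, and parabolic smoothing
compensates for a rough source. This suits our connection, because its electric curvature
$\cF_{0j}$ is only controlled in $\nabla L^2+L^1$.

Since $\cA$ is large and nonabelian, we impose the heat gauge relative to a frozen
background, as in the DeTurck trick \cite{DT,Do}. Fix a time $t_0$ and set
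\[
\uA_j=\cA_j(t_0),\qquad \un_j=\partial_j+[\uA_j,\cdot\,],\qquad b_j=a_j-\uA_j .
\]
Our gauge condition is
\begin{equation}\label{heat}
a_0=\un_jb_j,\qquad g(t_0)=1 .
\end{equation}
We will see that in this gauge $a_x(t)$ converges in $L^4$ at the blow-up time. The whole
singularity is then carried by a convergent family of holomorphic functions with values in
$\C^2$, and the solitons appear at the zeros of the limit.

We can now state the main results.

\begin{thm}[Finite time]\label{t:finite}
Let $T<\infty$ and let $\phi$ be a solution on $[0,T)$ with $E(\phi(t))\le E_0$ for all $t$.
Then there exist $K\ge0$, distinct points $z_1,\dots,z_K$, integers $d_k\ge1$, a function
$\phi^*\in L^2$, and solitons $S_k(t)\in\cM_{d_k}$, defined for $t$ near $T$ by polynomials
with continuous coefficients, such that the following hold.

a) Resolution: with $\vartheta=(32\max\{1,d_1,\dots,d_K\})^{-1}$,
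\begin{equation}\label{resolution}
\Big\|\phi(t)-\phi^*-\sum_{k=1}^KS_k(t)\Big\|_{L^2}\ls_\phi (T-t)^{\vartheta},
\qquad M(\phi)=M(\phi^*)+8\pi\sum_{k=1}^Kd_k .
\end{equation}
Moreover, $K=0$ if and only if $\phi$ is bounded in $H^1$.

b) Concentration: for each $k$ and each $R>0$,
\begin{equation}\label{scale}
\limsup_{t\to T}\|S_k(t)\|_{L^2(|z-z_k|\ge R(T-t))}\le\frac{\sqrt{8E_0}}{R}.
\end{equation}

c) Regularity of the radiation: there is $\zeta\in H^1$ with $E(\zeta)\le E_0$ such that
\begin{equation}\label{radiation}
\phi^*=\zeta\prod_{k=1}^K\Big(\frac{z-z_k}{|z-z_k|}\Big)^{2d_k}.
\end{equation}
\end{thm}

In particular the theorem applies, with $K\ge1$, to every $H^1$ solution that blows up in
finite time.

\begin{thm}[Infinite time]\label{t:global}
Let $\phi_0\in H^1$ with $|x|\phi_0\in L^2$, and assume that its maximal solution $\phi$
exists on $[0,\infty)$. Then there exist $K\ge0$, distinct velocities
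$v_1,\dots,v_K\in\R^2$, integers $d_k\ge1$, solitons $S_k(t)\in\cM_{d_k}$ and
$\phi_+\in L^2$ such that
\[
\lim_{t\to\infty}\Big\|\phi(t)-e^{it\Delta}\phi_+
-\sum_{k=1}^Ke^{i(\frac12v_k\cdot x-\frac14|v_k|^2t)}S_k(t,x-v_kt)\Big\|_{L^2}=0 .
\]
Furthermore $M(\phi)=M(\phi_+)+8\pi\sum d_k$, and for each $R>0$
\[
\limsup_{t\to\infty}\|S_k(t)\|_{L^2(|x|\ge R)}\le R^{-1}\|x\phi_0\|_{L^2}.
\]
\end{thm}

Together the two theorems cover all data of finite energy and variance. The scale $T-t$ in
\eqref{scale} is attained, for instance by the pseudoconformal transform of $S[(z^2,1)^T]$.
By part (c) one can restart the flow from $\zeta$ after a blow-up, and this has to be done
at most $M(\phi)/8\pi$ times.

We do not treat global solutions of infinite variance, and we do not determine which paths
$S_k(t)$ actually occur. We also make no attempt to optimize $\vartheta$, or to recover the
logarithmic improvement of \eqref{scale} that \cite{KKO2} obtains for radial solutions.

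\section{Reductions using the heat gauge}\label{s:red}

In Sections \ref{s:red}, \ref{s:sol} and \ref{s:rad}, $\phi$ is a solution as in
Theorem~\ref{t:finite}. Implicit constants in estimates for $\phi$ may depend on $\phi$ and
on the spatial region, but not on $t$. Define
\begin{equation}\label{Lambda}
\Lambda(t,x)=\frac1{4\pi}\int\log\frac{|x-y|}{\la y\ra}\,|\phi(t,y)|^2dy,\qquad
s=e^{\Lambda/2}e_2,
\end{equation}
where $e_1,e_2$ is the standard basis of $\C^2$. Then $A_+=-i\partial_+\Lambda$. Hence
$\Lambda(t)\in W^{1,4}_{loc}$ is continuous and $s(t)$ has no zeros.

\begin{lem}\label{l:id}
The following identities hold.

a) Charge flux: for real, bounded, Lipschitz $\chi(x)$,
\begin{equation}\label{flux}
\frac d{dt}\int\chi|\phi|^2dx=2\Im\int\partial_-\chi\;\bar\phi\,\xi\,dx .
\end{equation}
In particular $M$ is conserved, and
\begin{equation}\label{flux2}
\big|\|\chi\phi(t)\|_{L^2}-\|\chi\phi(t')\|_{L^2}\big|
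\le\sqrt{8E_0}\,\|\partial_x\chi\|_{L^\infty}|t-t'|.
\end{equation}

b) Curvature:
\begin{equation}\label{curv}
\cF_{12}=\frac{i}{2\sqrt2}(\xi N+\bar\xi N^*),\qquad
\cF_{01}-i\cF_{02}=\frac i2\phi\bar\xi\,\sigma+\frac i{\sqrt2}\nabla_-(\xi N).
\end{equation}

c) Holomorphic section:
\begin{equation}\label{section}
\nabla_+s=0,\qquad \phi=\sqrt2\,\frac{\det(\nabla_-s,s)}{|s|^2}.
\end{equation}
\end{lem}

\begin{proof}
a) Since $\partial_-(\bar\phi\xi)=|\xi|^2+\bar\phi D_-\xi$, equation \eqref{CSSC} gives
\begin{equation}\label{cont}
\partial_t|\phi|^2=-2\Im\partial_-(\bar\phi\xi),
\end{equation}
and with it \eqref{flux}. Applying \eqref{flux} to $\chi^2$ and using
$\|\xi\|_{L^2}\le\sqrt{2E_0}$, we get \eqref{flux2}. Bounds of this type are familiar from
\cite{Ba,KKO2}.

b) We use $[\sigma,N]=2N$, $[\sigma,N^*]=-2N^*$ and $[N,N^*]=\sigma$ to compute
\[
2i\cF_{12}=\partial_-\cA_+-\partial_+\cA_-+[\cA_-,\cA_+]
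=-\Big(\partial_1A_2-\partial_2A_1+\frac12|\phi|^2\Big)\sigma-\frac1{\sqrt2}(\xi N+\bar\xi N^*).
\]
The coefficient of $\sigma$ vanishes, which proves the first identity. Next, by \eqref{CSSC}
and \eqref{cont},
\[
\partial_tA_+-\partial_+V
=\partial_+\Delta^{-1}\big(i\Im\partial_-(\bar\phi\xi)+\Re\partial_-(\bar\phi\xi)\big)=\bar\phi\xi .
\]
Therefore
\[
\cF_{01}-i\cF_{02}=\frac i2(\partial_tA_--\partial_-V)\sigma+\frac1{\sqrt2}(\partial_t\phi+iV\phi)N
=\frac i2\phi\bar\xi\,\sigma+\frac i{\sqrt2}(D_-\xi)N .
\]
Finally $(D_-\xi)N=\nabla_-(\xi N)$, because $[N,N]=0$.

c) Since $N^*e_2=0$, we have $\cA_+e_2=-\frac i2A_+e_2=-\frac12\partial_+\Lambda\,e_2$. Thus
$\nabla_+s=0$. Since $Ne_2=e_1$, the first component of $\nabla_-s$ is
$e^{\Lambda/2}\phi/\sqrt2$. This gives the formula for $\phi$.
\end{proof}

Our main analytic result concerns general connections whose curvature has the structure
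\eqref{curv}. It is stated in terms of the sum spaces
\[
Z_0=L^1(\R^2)+L^2(\R^2),\qquad Z_1=L^{\frac43}(\R^2)+L^2(\R^2).
\]

\begin{prop}[Heat gauge]\label{p:heat}
There is an absolute constant $c\in(0,1)$ with the following property. Let $I=[t_0,T)$ and
let $\cA_\alpha\in C(I;L^4)$ be $\su$-valued. Assume that
\[
\cF_{0j}=G_j+\nabla_kH_{jk},\qquad \cF_{12},H\in C(I;L^2),\qquad G\in C(I;Z_0),
\]
where $G$ and $H$ are $\su$-valued, and that
\[
\sup_{t\in I}\big(\|\cF_{12}\|_{L^2}+\|H\|_{L^2}+\|G\|_{Z_0}\big)\le\Gamma,\qquad
T-t_0\le c(1+\Gamma)^{-8}.
\]
Then there is a continuous $g:I\times\R^2\to SU(2)$, with $\partial_xg(t)\in L^4$ for each
$t$, such that the connection \eqref{a} satisfies \eqref{heat} and
\begin{equation}\label{heatbd}
\|a_x(t)-a_x(t')\|_{L^4}\ls(1+\Gamma)|t-t'|^{\frac18},\qquad \|a_0\|_{L^8(I;Z_1)}\le1 .
\end{equation}
\end{prop}

The proof is deferred to Sections \ref{s:lin} and \ref{s:conn}. What matters is that the
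length of $I$ depends only on the curvature, and not on the size of $\cA(t_0)$.

For the connection \eqref{cA}, the matrices $\cF_{01}$ and $-i\cF_{02}$ are the
skew-Hermitian and Hermitian parts of the second expression in \eqref{curv}. So the
hypotheses on the curvature hold with $\Gamma\ls E_0^{1/2}(1+M^{1/2})$. We fix $t_0$ close
enough to $T$ and take $g$ and $a$ from the proposition. By \eqref{heatbd}, $a_x$ extends to
a function in $C^{1/8}([t_0,T];L^4)$. The identities \eqref{section} are gauge invariant, so
for each $t<T$
\begin{equation}\label{sectiong}
(\partial_++a_+)(gs)=0,\qquad
\phi=\sqrt2\,\frac{\det\big((\partial_-+a_-)(gs),gs\big)}{|gs|^2}.
\end{equation}
Our next step is to show that $gs$ also has a limit at time $T$.

\begin{lem}\label{l:gs}
Let $B$ be a disc. Then $gs$ is bounded on $[t_0,T)\times B$ and extends to a function in
$C^{7/8}([t_0,T];L^1(B))$. Its value at time $T$ is nonzero almost everywhere.
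\end{lem}

\begin{proof}
From $|x-y|\le\la x\ra\la y\ra$ we get $\Lambda\le\frac M{4\pi}\log\la x\ra$, so $gs$ is
bounded on $B$. If $|\eta|\le1$, the function
\[
y\mapsto\int_B\eta(x)\log\frac{|x-y|}{\la y\ra}\,dx
\]
is bounded and Lipschitz, with constants depending only on $B$. By \eqref{flux} and duality,
\[
\|\Lambda(t)-\Lambda(t')\|_{L^1(B)}\ls|t-t'|.
\]
Next, $\partial_tg=g\cA_0-a_0g$, and $\|V\|_{L^1(B)}\ls\|\bar\phi\xi\|_{L^1}\ls1$. Together
with \eqref{heatbd} this yields
\[
\|g(t)-g(t')\|_{L^1(B)}\ls|t-t'|^{\frac78}.
\]
The exponential is Lipschitz on sets bounded from above, so the H\"older bound for $gs$
follows. The limit has modulus $e^{\Lambda(T)/2}$, and $\Lambda(T)\in L^1(B)$ is finite almost
everywhere.
\end{proof}

Finally we remove $a_+$ from \eqref{sectiong} by a complex gauge transformation.

\begin{lem}\label{l:frame}
Each $z_0\in\C$ is the center of a disc $B$ on which $gs=hw$, where
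\[
h\in C^{\frac18}\big([t_0,T];W^{1,4}(B;SL(2,\C))\big),\qquad
w\in C^{\frac18}\big([t_0,T];C^1(\bar B;\C^2)\big),\qquad h(T,z_0)=1 .
\]
The function $w(t)$ is holomorphic. It has no zeros if $t<T$, and $w(T)\not\equiv0$.
\end{lem}

\begin{proof}
Let $B$ have radius $r$. The operator
\[
h\mapsto\frac1{2\pi z}*(\mathbf 1_B\,a_+(t)h)
\]
has norm $O(r^{1/2}\|a_+(t)\|_{L^4})$ on $C(\bar B)$. By the Calder\'on-Zygmund inequality it
maps $C(\bar B)$ into $W^{1,4}(B)$. Hence for small $r$, independent of $t\in[t_0,T]$, the
equation
\[
h=1-\frac1{2\pi z}*(\mathbf 1_B\,a_+h)
\]
has a solution with $\|h-1\|_{L^\infty}\le\frac1{10}$. In $W^{1,4}(B)$ this solution is a
Lipschitz function of $a_+\in L^4$, and it satisfies $\partial_+h+a_+h=0$.

Since $a_+$ has trace zero, $\det h$ is holomorphic, and it is close to $1$. We divide $h$ by
$\sqrt{\det h}$ and then multiply on the right by the constant matrix $h(T,z_0)^{-1}$. The
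new $h$ solves the same differential equation and has the stated properties.

By \eqref{sectiong}, $w=h^{-1}gs$ is holomorphic. By Lemma~\ref{l:gs} it belongs to
$C^{1/8}([t_0,T];L^1(B))$ and $w(T)\not\equiv0$. Cauchy's estimates give the $C^1$ bound after
halving the radius.
\end{proof}

\section{Linear estimates}\label{s:lin}

Here $\uA_1,\uA_2\in C_c^\infty(\R^2;\su)$, and $\uD=\un_j\un_j$ acts on $\su$-valued
functions. It is self-adjoint and nonpositive. We need bounds for its heat flow that do not
depend on $\uA$. They come from the spectral theorem and from the diamagnetic inequality
\cite{HSU},
\begin{equation}\label{dia}
|e^{t\uD}v|\le e^{t\Delta}|v| .
\end{equation}
All implicit constants in this section and the next are absolute.

\begin{lem}\label{l:heat}
For $0<t\le1$ and $\ell=0,1$ we have
\begin{align}
\|\partial_t^\ell e^{t\uD}\|_{Z_0\to L^4}+\|\partial_t^\ell e^{t\uD}\un\|_{L^2\to L^4}
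&\ls t^{-\frac34-\ell},\label{h1}\\
\|\un e^{t\uD}\|_{Z_0\to Z_1}&\ls t^{-\frac34}.\label{h2}
\end{align}
\end{lem}

\begin{proof}
By \eqref{dia}, $\|e^{t\uD}\|_{L^p\to L^q}\ls t^{1/q-1/p}$ for $p\le q$. By the spectral
theorem,
\[
\|\uD^\ell e^{t\uD}\|_{L^2\to L^2}\ls t^{-\ell},\qquad
\|\un\,\uD^\ell e^{t\uD}\|_{L^2\to L^2}+\|\uD^\ell e^{t\uD}\un\|_{L^2\to L^2}\ls t^{-\frac12-\ell}.
\]
Factoring the semigroup through $L^2$ gives \eqref{h1}. The $L^2$ part of \eqref{h2} follows
as well.

For the $L^1$ part of \eqref{h2} we use a weighted energy bound, as in \cite{CD}. By
Minkowski's inequality it is enough to consider $u=e^{t\uD}(v\delta_y)$ with $|v|=1$. Let
$\omega=\la(x-y)/\sqrt t\ra$. Then \eqref{dia} and the bounds above give
\[
\|\omega^2u\|_{L^2}\ls t^{-\frac12},\qquad \|u\,\partial_x\omega\|_{L^2}\ls t^{-1},\qquad
\|\uD u\|_{L^2}\ls t^{-\frac32}.
\]
We integrate by parts, first with a truncated weight, to obtain
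\[
\|\omega\un u\|_{L^2}^2\le\|\omega^2u\|_{L^2}\|\uD u\|_{L^2}
+2\|u\,\partial_x\omega\|_{L^2}\|\omega\un u\|_{L^2}.
\]
Thus $\|\omega\un u\|_{L^2}\ls t^{-1}$. Since $\|\omega^{-1}\|_{L^4}\ls t^{1/4}$, H\"older's
inequality gives $\|\un u\|_{L^{4/3}}\ls t^{-3/4}$.
\end{proof}

\begin{lem}\label{l:duh}
Let $I=[t_0,t_0+\delta]$ with $\delta\le1$, and let
\[
u(t)=\int_{t_0}^te^{(t-t')\uD}(\un_kX_k+Y)(t')\,dt' .
\]
Then, with all norms taken over $I$,
\begin{align}
\|u(t)-u(t')\|_{L^4}&\ls|t-t'|^{\frac18}\big(\|X\|_{L^8L^2}+\|Y\|_{L^8Z_0}\big),\label{d1}\\
\|\un u\|_{L^8Z_1}&\ls\|X\|_{L^8L^2}+\delta^{\frac14}\|Y\|_{L^8Z_0}.\label{d2}
\end{align}
\end{lem}

\begin{proof}
Let $\mathcal K(t)$ be either $e^{t\uD}:Z_0\to L^4$ or $e^{t\uD}\un:L^2\to L^4$, extended by
zero to $t<0$. Let $0<\eta<1$. Using \eqref{h1} with $\ell=0$ for $t<2\eta$ and with $\ell=1$
for $t>2\eta$, we find
\[
\int_0^1\|\mathcal K(t)-\mathcal K(t-\eta)\|^{\frac87}dt
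\ls\int_0^{2\eta}t^{-\frac67}dt+\eta^{\frac87}\int_\eta^\infty t^{-2}dt\ls\eta^{\frac17}.
\]
Now \eqref{d1} follows from H\"older's inequality in time.

In \eqref{d2}, the contribution of $Y$ is bounded by \eqref{h2} and Young's inequality. The
contribution of $X$ equals
\[
\mathcal U\int_{t_0}^t\uD e^{(t-t')\uD}\,\mathcal U^*X(t')\,dt',\qquad
\mathcal U=\un(-\uD)^{-\frac12},
\]
where $\mathcal U$ is an $L^2$ isometry. By de Simon's theorem \cite{dS}, convolution with
$\uD e^{t\uD}$ is bounded on $L^q_tL^2_x$ for $1<q<\infty$. The constant is the same for all
nonpositive self-adjoint generators. We apply this with $q=8$.
\end{proof}

\section{Estimates on the connection}\label{s:conn}

We now prove Proposition~\ref{p:heat}, first for smooth connections and then by
approximation.

{\bf Step 1:} {\em The equations.} Assume that $\cA$, $G$ and $H$ are smooth and compactly
supported in $[t_0,T']\times\R^2$, where $T'<T$. By \eqref{a}, the condition \eqref{heat} is
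the equation
\[
\partial_tg\,g^{-1}=g\cA_0g^{-1}-\un_j\big(g\cA_jg^{-1}-\partial_jg\,g^{-1}-\uA_j\big),
\qquad g(t_0)=1 .
\]
This is the harmonic map heat flow into $SU(2)$, with additional tangential terms that are at
most linear in $\partial_xg$ and have smooth, compactly supported coefficients. By the
standard theory of semilinear heat equations it has a local solution with
$g-1\in C_tH^\infty$. Since $L^4$ is a subcritical space for $\partial_xg$, the solution
continues as long as $\|\partial_xg\|_{L^4}$ is bounded. We have $\partial_jg=g\cA_j-a_jg$, so
it suffices to bound $\|b\|_{L^4}$.

Write $G^g=gGg^{-1}$, and similarly for $H$ and $\cF$. Let $\uF$ be the curvature of $\uA$.
The curvature of $a$ is $\cF^g$, so
\begin{align*}
\partial_tb_j-\un_ja_0-[b_j,a_0]&=G_j^g+\un_kH^g_{jk}+[b_k,H^g_{jk}],\\
\un_jb_k-\un_kb_j+[b_j,b_k]&=\cF^g_{jk}-\uF_{jk}.
\end{align*}
By \eqref{heat}, $\un_ja_0=\un_k\un_jb_k+[\uF_{jk},b_k]$. Combining the three identities we
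arrive at the heat equation
\begin{equation}\label{beq}
(\partial_t-\uD)b_j=\un_kX_{jk}+Y_j,\qquad b(t_0)=0,
\end{equation}
where
\begin{align*}
X_{jk}&=H^g_{jk}+\cF^g_{jk}-\uF_{jk}-[b_j,b_k],\\
Y_j&=G_j^g+[b_k,H^g_{jk}]+[\uF_{jk},b_k]+[b_j,a_0].
\end{align*}

{\bf Step 2:} {\em The a priori bound.} Let $\delta=T-t_0$ and
\[
\cN(t)=\|b\|_{L^\infty([t_0,t];L^4)}+\|a_0\|_{L^8([t_0,t];Z_1)} .
\]
Conjugation by $g$ preserves pointwise norms. We also have
\[
L^4\cdot Z_1\subset L^1+L^{\frac43}\subset Z_0 .
\]
Hence on $[t_0,t]$
\begin{equation}\label{XY}
\|X\|_{L^8L^2}\ls\delta^{\frac18}(\Gamma+\cN^2),\qquad
\|Y\|_{L^8Z_0}\ls\Gamma+\Gamma\cN+\cN^2 .
\end{equation}
We apply Lemma~\ref{l:duh} to \eqref{beq}, using $b(t_0)=0$ and $a_0=\un_jb_j$, and obtain
\[
\cN\ls\delta^{\frac18}(\Gamma+\Gamma\cN+\cN^2).
\]
The function $\cN$ is continuous and vanishes at $t_0$. If $c$ is small, it follows that
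$\cN\le1$ for as long as $g$ exists. Thus $g$ exists on all of $[t_0,T']$. The bounds
\eqref{heatbd} follow from $\cN\le1$, \eqref{XY} and \eqref{d1}.

{\bf Step 3:} {\em Approximation.} Now let $\cA$ be as in the proposition and fix $T'<T$. Let
$\rho_n$ be a space-time mollifier at scale $1/n$ which samples only later times. Let
$\chi_n=\chi(x/n)$, where $\chi\in C_c^\infty$ equals $1$ near the origin. Set
\[
\cA^n=\chi_n(\rho_n*\cA),\qquad H^n=\chi_n(\rho_n*H),\qquad
G^n_j=\cF^n_{0j}-\nabla^n_kH^n_{jk}.
\]
Derivatives commute with $\rho_n*$, and $\|\partial_x\chi_n\|_{L^4}\to0$. The quadratic terms
are continuous as maps $L^4\times L^4\to L^2$ and $L^4\times L^2\to Z_0$. Therefore, uniformly
on $[t_0,T']$,
\[
\cA^n\to\cA\ \text{ in }L^4,\qquad (\cF^n_{12},H^n)\to(\cF_{12},H)\ \text{ in }L^2,\qquad
G^n\to G\ \text{ in }Z_0 .
\]
For large $n$ the first two steps apply with $\Gamma+1$ in place of $\Gamma$, and they give
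$g^n$ and $a^n$ satisfying \eqref{heatbd} uniformly. We have
\begin{equation}\label{dg}
\partial_\alpha g^n=g^n\cA^n_\alpha-a^n_\alpha g^n .
\end{equation}
So $\partial_xg^n$ is bounded in $L^\infty L^4$ and $\partial_tg^n$ is bounded in
$L^8L^1_{loc}$. By interpolation the $g^n$ are locally equicontinuous in $(t,x)$.

Along a subsequence, $g^n\to g$ locally uniformly, $a^n_x(t)\rightharpoonup a_x(t)$ in $L^4$
for every $t$, and $a_0^n\rightharpoonup a_0$ in $L^8Z_1$. The relations \eqref{dg} and
\eqref{heat} and the bounds \eqref{heatbd} pass to the limit. A diagonal argument as
$T'\to T$ completes the proof. \qed

\section{Soliton terms}\label{s:sol}

In this section we prove the resolution near a single point. We write $\tau=T-t$.

\begin{prop}\label{p:local}
For each $z_0\in\C$ there exist an integer $d\ge0$, a disc $B$ centered at $z_0$, a function
$\phi_B^*\in L^4(B)$, and solitons $S(t)\in\cM_d$, defined for $t$ near $T$ by polynomials with
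continuous coefficients, such that
\begin{equation}\label{local}
\|\phi(t)-S(t)-\phi_B^*\|_{L^2(B)}\ls\tau^{\vartheta_d},\qquad
\|S(t)\|_{L^2(|z-z_0|\ge\tau^{2\vartheta_d})}\ls\tau^{\frac1{16}},
\end{equation}
where $\vartheta_d=(32\max\{d,1\})^{-1}$. If $d=0$, then $\phi(t)\to\phi_B^*$ in $L^4(B)$.
\end{prop}

\begin{proof}
Take $z_0=0$, let $h$ and $w$ be as in Lemma~\ref{l:frame}, and put $\epsilon=\tau^{1/8}$. We
define $d$ to be the order of vanishing of $w(T)$ at $0$.

{\bf Step 1:} {\em The polynomials.} We replace $(h,w)$ by $(hL,L^{-1}w)$ for a suitable
constant $L\in SU(2)$, so that the leading Taylor coefficient of $w(T)$ is a multiple of
$e_2$. Then
\[
h(T,0)\in SU(2),\qquad w_2(T)\ \text{vanishes exactly to order }d,\qquad w_1(T)=O(z^{d+1}).
\]
Choose a disc $B'$ centered at $0$ such that $w_2(T)\ne0$ on $\overline{B'}\setminus\{0\}$, and let
$B$ be the concentric disc of half the radius. For $t$ near $T$, Rouch\'e's theorem shows that
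$w_2(t)$ has $d$ zeros in $B'$. Let $Q$ be the monic polynomial with these zeros, and set
\[
U=\frac{w_2}{Q},\qquad
f(z)=\frac1{2\pi i}\oint_{\partial B'}\frac{w_1(y)}{w_2(y)}\frac{dy}{y-z}.
\]
Both functions are holomorphic in $B'$, and $U$ has no zeros. The difference $w_1/w_2-f$ is
the sum of the principal parts of $w_1/w_2$ in $B'$. It therefore equals $P/Q$ with
$\deg P<d$, and we have
\begin{equation}\label{factor}
gs=U\,m\,p,\qquad m=h\begin{pmatrix}1&f\\0&1\end{pmatrix},\qquad
p=\begin{pmatrix}P\\Q\end{pmatrix}.
\end{equation}
For $t<T$ the polynomials $P$ and $Q$ are coprime, since $w(t)$ has no zeros. Hence
$S[p]\in\cM_d$. At $t=T$ we have $Q=z^d$, $P=0$ and $f(0)=0$.

The power sums of the zeros of $Q$ are $\frac1{2\pi i}\oint_{\partial B'}y^jw_2'/w_2\,dy$.
It follows that the coefficients of $Q$ and $P$, as well as $U,f\in C^1(\bar B)$, are
Lipschitz functions of $w\in C^1(\overline{B'})$ near $w(T)$. In particular they are continuous in
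$t$, and
\begin{equation}\label{close}
\begin{gathered}
\|U(t)-U(T)\|_{C^1(\bar B)}+\|m(t)-m(T)\|_{W^{1,4}(B)}\ls\epsilon,\\
\text{the coefficients of $P$ and of $Q-z^d$ are }O(\epsilon).
\end{gathered}
\end{equation}
Note also that $\det m=1$ and $m(T,0)\in SU(2)$, and that $U^{\pm1}$ and $m^{\pm1}$ are
uniformly bounded on $B$.

{\bf Step 2:} {\em An exact formula for $\phi$.} We insert \eqref{factor} into
\eqref{sectiong}. The term in which the derivative falls on $U$ drops out of the determinant.
Since $\partial_-p=2p'$ and $\det(mp',mp)=P'Q-PQ'$, we obtain
\begin{equation}\label{exact}
\phi=\mu\,S[p]+\cR\qquad\text{on }B,
\end{equation}
where
\[
\mu=\frac{U^2}{|U|^2}\,\frac{|p|^2}{|mp|^2},\qquad
\cR=\sqrt2\,\frac{U^2}{|U|^2}\,\frac{\det\big((\partial_-m+a_-m)p,\,mp\big)}{|mp|^2}.
\]
The term $\cR$ depends on $p$ only through $p/|p|$, and
\[
|\cR|\ls|\partial_xm|+|a_x| .
\]
So $\cR(t)$ is bounded in $L^4(B)$, up to and including $t=T$. We define
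\[
\phi^*_B=\cR(T),\qquad e^{i\gamma}=\frac{U(T,0)}{|U(T,0)|},\qquad
S(t)=S[e^{i\gamma}p]=e^{2i\gamma}S[p].
\]
If $d=0$, then $p=e_2$ and $S=0$. In this case \eqref{close} and \eqref{heatbd} give
$\|\phi(t)-\phi^*_B\|_{L^4(B)}\ls\epsilon$, and we are done.

{\bf Step 3:} {\em The errors for $d\ge1$.} Let $\rho=\epsilon^{1/(2d)}=\tau^{2\vartheta_d}$.
For $|z|\ge\rho/2$, \eqref{close} gives
\begin{equation}\label{outer}
|z^{-d}p-e_2|\ls\epsilon\big(|z|^{-d}+|z|^{-1}\big)\ls\epsilon^{\frac12}.
\end{equation}
Thus $P/Q$ is holomorphic there and obeys the same bound. By Cauchy's estimate,
\[
|S[p]|\le\sqrt8\,|(P/Q)'|\ls\epsilon\big(|z|^{-d-1}+|z|^{-2}\big),\qquad|z|\ge\rho .
\]
The $L^2$ norm of the right side over $|z|\ge\rho$ is $O(\epsilon\rho^{-d})=O(\epsilon^{1/2})$.
This is the second bound in \eqref{local}.

Since $m(T,0)$ is unitary and $W^{1,4}(B)\subset C^{1/2}(\bar B)$, we have
$|\mu-e^{2i\gamma}|\ls\epsilon+|z|^{1/2}$ on $B$. We split $B$ at $|z|=\rho$ and use
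$\|S[p]\|_{L^2}^2=8\pi d$ to get
\[
\|\mu S[p]-S(t)\|_{L^2(B)}\ls\epsilon+\rho^{\frac12}+\epsilon^{\frac12}\ls\rho^{\frac12}.
\]
For the remainder, \eqref{close}, \eqref{outer} and \eqref{heatbd} yield
\[
\|\cR(t)-\cR(T)\|_{L^4(B\cap\{|z|\ge\rho\})}\ls\epsilon^{\frac12}.
\]
On $|z|\le\rho$, the $L^4$ bound and H\"older's inequality show that the $L^2$ norms of
$\cR(t)$ and $\cR(T)$ are $O(\rho^{1/2})$. As $\rho^{1/2}=\tau^{\vartheta_d}$, the first bound
in \eqref{local} follows from \eqref{exact}.
\end{proof}

\section{The radiation}\label{s:rad}

Here we complete the proof of Theorem~\ref{t:finite}. The one remaining region is a
neighborhood of spatial infinity, where the charge is small and the energy is coercive.

\begin{lem}\label{l:ext}
Let $\Omega=\{|x|>4R\}$ with $R$ sufficiently large. Then for $t,t'\in[0,T)$,
\[
\|\phi(t)\|_{L^4(\Omega)}\ls1,\qquad\|\phi(t)-\phi(t')\|_{L^2(\Omega)}\ls|t-t'|^{\frac12}.
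\]
\end{lem}

\begin{proof}
By \eqref{flux2}, $\sup_t\|\phi(t)\|_{L^2(|x|>R)}\to0$ as $R\to\infty$. Let $0\le\chi\le1$ be
smooth, with $\chi=0$ for $|x|\le R$ and $\chi=1$ for $|x|\ge2R$. Put $u=\chi\phi$. Then
\[
\|D_xu\|_{L^2}^2=\|D_+u\|_{L^2}^2+\tfrac12\big\|\chi|\phi|^2\big\|_{L^2}^2,
\]
and the first term on the right is bounded. For the second we write
\[
\partial_x(\chi|\phi|^2)=2|\phi|\,\partial_x|u|-|\phi|^2\partial_x\chi .
\]
The embedding $\dot W^{1,1}\subset L^2$ and the inequality $|\partial_x|u||\le|D_xu|$ give
\[
\big\|\chi|\phi|^2\big\|_{L^2}\le C\|\phi\|_{L^2(|x|>R)}\|D_xu\|_{L^2}+C\|\partial_x\chi\|_{L^\infty}M
\]
with an absolute constant $C$. For large $R$ the first term can be absorbed. Thus $D_x\phi$
is bounded in $L^2(|x|>2R)$ and $\phi$ is bounded in $L^4(|x|>2R)$.

It follows that the sources $|\phi|^2$ and $\bar\phi\xi$ in \eqref{CSSC} are bounded in
$L^1(\R^2)$ and in $L^{4/3}(|x|>2R)$. Hence $A_x$ and $V$ are bounded in $L^4(|x|>3R)$. Let
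$\chi_1$ be a smooth cutoff supported in $|x|>3R$ and equal to $1$ on $\Omega$. Then
$\chi_1\phi$ is bounded in $H^1$, while
\[
\partial_t(\chi_1\phi)=i\chi_1(\partial_-\xi+iA_-\xi-V\phi)
\]
is bounded in $H^{-1}$. Interpolation gives the H\"older bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:finite}]
a) Let $d(z_0)$ be the integer in Proposition~\ref{p:local}. By \eqref{local}, every
neighborhood of $z_0$ carries charge at least $8\pi d(z_0)-o(1)$ as $t\to T$. So there are
only finitely many points $z_1,\dots,z_K$ with $d_k=d(z_k)\ge1$. Let $S_k(t)$ be the
corresponding solitons. By \eqref{local},
\begin{equation}\label{tail}
\|S_k(t)\|_{L^2(|z-z_k|\ge r)}\ls_r\tau^{\frac1{16}}\qquad\text{for every }r>0 .
\end{equation}
We shrink the disc attached to each point $z_0$ so that its closure contains no $z_k$ other
than $z_0$. We take $R$ in Lemma~\ref{l:ext} larger than all $|z_k|$, and cover
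$\{|x|\le4R\}$ by finitely many of the discs. On each of these discs, and on $\Omega$, the
function $\phi(t)-\sum S_k(t)$ converges in $L^2$ at the rate $\tau^\vartheta$, and the limit
is in $L^4$. This proves the estimate in \eqref{resolution}, with $\phi^*\in L^2\cap L^4$.
Combining it with \eqref{tail}, we get
\begin{equation}\label{measure}
|\phi(t)|^2\to|\phi^*|^2+8\pi\sum_kd_k\delta_{z_k}
\end{equation}
when tested against bounded continuous functions. This gives the identity for the charge.

If $K\ge1$, then \eqref{measure} rules out an $H^1$ bound. If $K=0$, then
Proposition~\ref{p:local} and Lemma~\ref{l:ext} show that $\phi$ is bounded in $L^4(\R^2)$.
Then $\|D_x\phi\|_{L^2}^2=\|\xi\|_{L^2}^2+\frac12\|\phi\|_{L^4}^4$ and $\|A_x\|_{L^4}$ are
bounded, and so is $\|\phi\|_{H^1}$.

b) Fix $\delta>0$ such that the closed disc $B_{2\delta}$ of radius $2\delta$ about $z_k$
contains no other $z_j$. For $0<r<\delta$ let
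\[
\chi=\min\big\{1,\ r^{-1}|z-z_k|,\ (2-\delta^{-1}|z-z_k|)_+\big\}.
\]
This function vanishes at every $z_j$, and $\|\partial_x\chi\|_{L^\infty}\le r^{-1}$. We let
$t'\to T$ in \eqref{flux2} and use \eqref{measure} to obtain
\[
\|\chi\phi(t)\|_{L^2}\le\|\phi^*\|_{L^2(B_{2\delta})}+\sqrt{8E_0}\,r^{-1}\tau .
\]
Now choose $r=R\tau$, with $R$ as in \eqref{scale}. By \eqref{resolution} and \eqref{tail},
\[
\limsup_{t\to T}\|S_k(t)\|_{L^2(|z-z_k|\ge R\tau)}\le2\|\phi^*\|_{L^2(B_{2\delta})}+\frac{\sqrt{8E_0}}R .
\]
Letting $\delta\to0$ gives \eqref{scale}.

c) Let $\Theta$ be the product in \eqref{radiation} and set $\zeta=\bar\Theta\phi^*$, so that
$\zeta\in L^2\cap L^4$. Let $A^\zeta\in L^4$ be the potential generated by
$|\zeta|^2=|\phi^*|^2$, and let $O=\C\setminus\{z_1,\dots,z_K\}$.

By Proposition~\ref{p:local}, $\phi(t)\to\phi^*$ in $L^4_{loc}(O)$. Given a compact subset of
$O$, we split the source $|\phi|^2$ of $A_+$ with a cutoff which equals $1$ near that set and
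is compactly supported in $O$. We apply the Hardy-Littlewood-Sobolev inequality to the near
part and \eqref{measure} to the far part. This shows that
\[
A_+(t)\to A^\zeta_+-\sum_k\frac{2id_k}{\bar z-\bar z_k}=A_+^\zeta+i\bar\Theta\,\partial_+\Theta
\qquad\text{in }L^4_{loc}(O).
\]
Consequently $\xi(t)\to\Theta(\partial_++iA^\zeta_+)\zeta$ in the sense of distributions on
$O$, and
\[
\|(\partial_++iA^\zeta_+)\zeta\|_{L^2(O)}^2\le2E_0 .
\]
Since $A^\zeta\zeta\in L^2$, we get $\partial_+\zeta\in L^2(O)$. The points $z_k$ are
removable, because $\zeta\in L^4$ and the gradient of a cutoff at scale $r$ has $L^{4/3}$ norm
$O(r^{1/2})$. Thus $\partial_+\zeta\in L^2(\R^2)$. It follows that $\zeta\in H^1$ and
$E(\zeta)\le E_0$.
\end{proof}

\section{Conclusion}

We finish by proving Theorem~\ref{t:global}. As in \cite{KKO2}, we move $t=\infty$ to a finite
time with the pseudoconformal transformation.

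We apply \eqref{flux2} with $\chi=\min\{|x|,R\}$ and let $R\to\infty$. This shows that
$\cV(t)=\|x\phi(t)\|_{L^2}^2$ is finite and continuous, so $x\phi\in C_tL^2$. We also have the
virial identities \cite{BBS},
\[
\cV'=4\Im\int\bar z\,\bar\phi\,\xi\,dx,\qquad \cV''=16E .
\]
The first follows from \eqref{flux}. The second follows from its localized form
\[
\frac{d^2}{dt^2}\int\chi|\phi|^2dx
=\int4\,\partial_j\partial_k\chi\,\Re(\overline{D_j\phi}D_k\phi)-\Delta\chi\,|\phi|^4-\Delta^2\chi\,|\phi|^2\,dx,
\qquad\chi\in C_c^\infty,
\]
which passes from smooth solutions to their $H^1$ limits. Since $\|\xi\|_{L^2}^2=2E$, we
conclude that
\begin{equation}\label{pc}
\|(z+2itD_+)\phi(t)\|_{L^2}^2=\cV-t\cV'+8Et^2=\cV(0).
\end{equation}

For $t\ge1$ define $\psi$ by
\begin{equation}\label{psi}
\phi(t,x)=\frac1t\,e^{\frac{i|x|^2}{4t}}\,\psi\Big(-\frac1t,\frac xt\Big).
\end{equation}
Then $\psi\in C([-1,0);H^1)$, and $\psi$ is again a solution of \eqref{CSSC} \cite{JP2}.
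Indeed, the formulas in \eqref{CSSC} show that its potentials at $(-1/t,x/t)$ are $tA_x$ and
$t^2V+t\,x\cdot A_x$. These are the components of the one-form $V\,dt+A_j\,dx_j$ in the new
coordinates, so the computation is the same as for the free equation. By \eqref{pc},
\[
E(\psi(-1/t))=\tfrac18\|(z+2itD_+)\phi(t)\|_{L^2}^2=\tfrac18\|x\phi_0\|_{L^2}^2 .
\]
Theorem~\ref{t:finite} therefore applies to $\psi$ on $[-1,0)$, with
$\sqrt{8E_0}=\|x\phi_0\|_{L^2}$. It provides points $v_k$, degrees $d_k$, solitons
$\tilde S_k$ and a radiation term $\psi^*$. The transformation \eqref{psi} is unitary on
$L^2$, so we only have to identify the image of each term.

For the radiation, define $\phi_+$ by $\hat\phi_+(\eta)=4\pi i\,\psi^*(2\eta)$, where
$\hat u(\eta)=\int e^{-ix\cdot\eta}u\,dx$. Then $M(\phi_+)=M(\psi^*)$, and the usual asymptotic
formula for the free flow gives
\[
\Big\|\frac1t\,e^{\frac{i|x|^2}{4t}}\psi^*\Big(\frac xt\Big)-e^{it\Delta}\phi_+\Big\|_{L^2}\to0 .
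\]
For the solitons, set
\[
S_k(t,x)=\frac1t\,\tilde S_k\Big(-\frac1t,\,v_k+\frac xt\Big)\in\cM_{d_k}.
\]
Then \eqref{scale} becomes
\[
\limsup_{t\to\infty}\|S_k(t)\|_{L^2(|x|\ge R)}\le R^{-1}\|x\phi_0\|_{L^2}.
\]
The image of $\tilde S_k$ under \eqref{psi} is
\[
e^{\frac{i|x-v_kt|^2}{4t}}\,e^{i(\frac12v_k\cdot x-\frac14|v_k|^2t)}\,S_k(t,x-v_kt).
\]
The first factor tends to $1$ uniformly on $|x-v_kt|\le R$ for each $R$. By the preceding
bound it can be dropped at the cost of an error $o(1)$ in $L^2$. This proves
Theorem~\ref{t:global}. \qed

\end{document}
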